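\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\irr}{\operatorname{irr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\dR}{\mathrm{dR}}
\renewcommand{\Re}{\operatorname{Re}}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
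\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}

\begin{document}

\title[Effective boundedness for flat connections]{Effective boundedness for flat connections with irregular singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a vector bundle of rank $r$ with an integrable connection on the complement of an arbitrary hypersurface in $\PP^n$, and let $d$ be the degree of this hypersurface weighted by the generic slopes of $M$. We prove that the second Chern character of the Deligne--Malgrange lattice of $M$ has absolute value at most $30r^3d^2$, which is sharp up to the constant. We also prove that the lattice is generically generated by global sections after a twist of order $nr^{3/2}d$. This answers the boundedness question of Esnault and Langer effectively, with the optimal dependence on the irregularity; the qualitative answer is a recent theorem of Mochizuki. As corollaries, $M$ is presented by a Pfaffian system of degree linear in $d$, and every holonomic module of multiplicity $e$ over the $n$-th Weyl algebra has a presentation of degree $O(ne^{5/2})$.
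\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X\subseteq\PP^N$ be a smooth complex projective variety of dimension $n$, let $D=\bigcup D_j$ be a reduced divisor, and let $M$ be an algebraic vector bundle of rank $r$ on $U=X-D$ with an integrable connection. The singularity of $M$ at the generic point of $D_j$ is measured by its \emph{highest slope} $\rho_j\geq0$, which vanishes exactly when $M$ is regular there. Fix a positive integer
\[
d\ \geq\ \sum_j(1+\lceil\rho_j\rceil)\deg D_j .
\]
The bundle $M$ has a canonical reflexive extension $E$ to $X$, its \emph{Deligne--Malgrange lattice} \cite{malgrange}.

On the projective line, $r$ and $d$ control the size of $M$ in a concrete way. One has $E=\bigoplus\calO(a_l)$ with $|a_l|\leq rd$ (Lemma~\ref{L:splitting}), so $M$ is given by a system of differential equations of degree $O(rd)$. In higher dimension $d$ still sees only the generic points of $D$, whereas $E$ is also affected by the \emph{turning points}, where the formal decomposition of $M$ breaks down. Esnault and Langer asked in 2014 whether connections of bounded rank and irregularity nevertheless form a bounded family. They proposed to bound the number of blow-ups that remove the turning points, and to deduce bounds for the Chern classes of $E$; see \cite[4.3.4]{kedlaya3} and the introduction of \cite{hu-teyssier}.

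Hu and Teyssier \cite{hu-teyssier} bounded the de Rham cohomology on surfaces, and the degree of the turning locus in any dimension. Mochizuki \cite{mochizuki-bounded} then answered the question affirmatively for a fixed pair $(X,D)$. He also proved boundedness for holonomic $\calD$-modules whose characteristic cycle is dominated by a fixed cycle. His method attaches to $M$ the spectral cover of a wild harmonic bundle and resolves all these covers in one family. The resulting theorems assert that a parameter space of finite type exists, without saying how large $E$ can be. To our knowledge, no explicit bound for $\ch_2(E)$, or for the degree of a system of equations presenting $M$, was known even on $\PP^2$.

\vspace{5pt}
In this paper we solve the effective form of the problem. For $X=\PP^n$ and an \emph{arbitrary} hypersurface $D$, we prove the following. (See Theorem~\ref{T:main} and Corollaries~\ref{C:pfaffian} and \ref{C:weyl}; other varieties are treated in Corollary~\ref{C:general}.)

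(1) One has $|\ch_2(E)|\leq30r^3d^2$. Both exponents are optimal.

(2) The sheaf $E(m)$ is generically generated by global sections for $m\geq48nr^{3/2}d$. The linear dependence on $d$ is optimal. The best exponent of $r$ lies between $1$ and $3/2$, and we do not determine it.

(3) In a suitable rational basis, the connection matrices of $M$ have numerators and a common denominator of degree at most $50nr^{5/2}d$. Again the dependence on $d$ is optimal.

(4) A holonomic module of Bernstein multiplicity $e$ over the $n$-th Weyl algebra can be presented with $e$ generators and relations of degree at most $600ne^{5/2}$. No condition is placed on its characteristic variety.

\vspace{5pt}
For (1) we follow the route proposed by Esnault and Langer on a general plane. We then deduce (2) from a theorem on arbitrary reflexive sheaves. Three points need care.

(a) The resolution theorem of Kedlaya and Mochizuki \cite{kedlaya1,mochizuki-wild} does not count the blow-ups. We show that $O(r^2d^2)$ of them suffice, which is the true order. As in \cite{hu-teyssier}, the turning points are detected by a de Rham Euler characteristic, through an index formula of the kind obtained by Kato \cite{kato} and Xiao \cite{xiao}. We need an estimate for this Euler characteristic that is linear in the rank when the \emph{slopes} are fixed. It comes from Bernstein's counting argument \cite{bernstein}, applied to the lattice.

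(b) The Chern classes of the lattice on a resolution must be estimated at a cost of only $O(r)$ for each blow-up. We use Mochizuki's vanishing theorem for parabolic Chern numbers and discard the terms which have a favorable sign. Chern classes of good lattices are also estimated in \cite{mochizuki-bounded}.

(c) General bounds for sheaves on $\PP^n$, such as those of \cite{elencwajg-forster,bertone-roggero}, control the regularity by polynomials in $c_2$, and do not give a linear bound in $d$. We need a twist of order $\sqrt{c_2}$. Hartshorne \cite{hartshorne} obtained this order for the first section of a reflexive sheaf of rank two on $\PP^3$. Theorem~\ref{T:sheaf} gives generic generation at this order, in every rank and dimension. Its proof looks for a plateau in a Hilbert function on a general plane, as in work of Davis \cite{davis} and Strano \cite{strano} on points and space curves. The resulting subsheaf is lifted to $\PP^n$ by a differentiation argument of Grauert--M\"ulich type \cite{oss}.

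\subsubsection*{Structure of the paper}
Section~\ref{S:lattices} reviews Deligne--Malgrange lattices and computes their Chern classes on a surface without turning points. Section~\ref{S:sheaves} proves the theorem on reflexive sheaves and involves no connections. In Section~\ref{S:main} we state the main theorem, derive its corollaries, and then prove it.

\subsection*{Notation and convention}
Varieties are defined over $\CC$. A \emph{connection} is an algebraic vector bundle of positive rank with an integrable connection $\nabla$. We write $\chi_\dR(M)$ for the Euler characteristic of its algebraic de Rham cohomology. On $\PP^n$, Chern classes are identified with numbers, $H_\infty$ is the complement of $\Aff^n$, and $\partial_i=\partial/\partial x_i$. A sheaf is \emph{generically generated} if its global sections span its generic stalk.

\section{Deligne--Malgrange lattices}\label{S:lattices}

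\subsection{The valuation along a divisor}
The material of this subsection is standard; see \cite{malgrange} and \cite[\S2]{kedlaya1}.

\subsubsection{Slopes and irregularities}
Let $M$ be a connection of rank $r$ on a dense open subset of a smooth variety $X$. Let $Z\subset X$ be a prime divisor with local equation $t$, and let $F_Z$ be the completion of $\CC(X)$ for the valuation $v$ along $Z$, with $v(t)=1$. Over a finite Galois extension of $F_Z$, the Hukuhara--Levelt--Turrittin theorem decomposes $M$ as
\begin{equation}\label{E:HLT}
\bigoplus_\alpha\Exp(\phi_\alpha)\otimes R_\alpha .
\end{equation}
Here $\Exp(\phi)$ is the rank one connection $\mathrm d+\mathrm d\phi$, and the $R_\alpha$ are regular. The classes of the $\phi_\alpha$ modulo the valuation ring, counted with multiplicity $\rank R_\alpha$, depend only on $M$. The \emph{highest slope} and the \emph{irregularity} along $Z$ are
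\[
\rho_Z=\max_\alpha\max\{0,-v(\phi_\alpha)\},\qquad
\irr_Z(M)=\sum_\alpha\rank R_\alpha\cdot\max\{0,-v(\phi_\alpha)\}.
\]
The irregularity is an integer, at most $r\rho_Z$. The highest slope of $\End M$ is at most that of $M$.

\subsubsection{The valuation}\label{SS:valuation}
Choose the $\phi_\alpha$ distinct modulo the valuation ring and permuted by the Galois group. Subtracting $\mathrm d\phi_\alpha$ from $\nabla$ on each summand gives a regular connection $\nabla^\reg$ on $M\otimes F_Z$. For a real number $w$, let $V^w$ be its Deligne lattice whose residue has eigenvalues with real part in $[w,w+1)$. We put
\[
v_Z(s)=\sup\{w\mid s\in V^w\}.
\]
The jumps of $V^\bullet$ in $[0,1)$, with multiplicities, are the \emph{weights} $w_{Z,1},\dots,w_{Z,r}$.

After extending scalars, $v_Z$ is the orthogonal sum of the valuations of the $R_\alpha$, for any decomposition \eqref{E:HLT}. So it is independent of the choices. It is compatible with field extensions (up to normalization), tensor operations, subconnections and quotients. For a vector field $\xi$ which is regular at the generic point of $Z$ and tangent to $Z$,
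\begin{equation}\label{E:slope}
v_Z(\nabla_\xi s)\geq v_Z(s)-\rho_Z .
\end{equation}
Conversely, if some lattice $L$ satisfies $\nabla_{t\partial_t}L\subseteq t^{-\rho}L$ with $\rho\geq0$, then $\rho_Z\leq\rho$.

\subsection{The lattice on a projective variety}

\begin{definition}
Let $X$ be smooth and projective, let $D=\bigcup D_j$ be a reduced divisor, and let $M$ be a connection on $X-D$. The \emph{Deligne--Malgrange lattice} $E$ is the sheaf of rational sections $s$ of $M$ with $v_Z(s)\geq0$ for all prime divisors $Z$. It is a coherent reflexive extension of $M$, and it does not change if $D$ is enlarged. We write $w_{jl}$ for the weights along $D_j$, and we put
\[
\Sigma=\sum_j(1+\lceil\rho_{D_j}\rceil)D_j,\qquad \Irr_X(M)=\sum_j\irr_{D_j}(M)D_j .
\]
We call $\Sigma$ the \emph{polar divisor} of $M$.
\end{definition}

By \eqref{E:slope} and reflexivity, $\nabla E\subseteq E\otimes\Omega^1_X(\Sigma)$. We also have
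\begin{equation}\label{E:c1}
c_1(E)=-\sum_{j,l}w_{jl}[D_j]\quad\text{in }H^2(X,\mathbb R).
\end{equation}
Indeed, if $\sigma$ is a nonzero rational section of $\det E$ and $\nabla\sigma=\omega\sigma$, then $\Re\res_Z\omega=\ord_Z\sigma+\sum_lw_{Z,l}$. The residue theorem for the closed form $\omega$ gives \eqref{E:c1}.

\subsubsection{Restriction and direct image}\label{SS:functorial}
Outside a closed subset of codimension two in $X$, the divisor $D$ is smooth and \eqref{E:HLT} extends over the completed local rings after adjoining a root of $t$, each $\phi_\alpha$ being zero or a unit times a negative power of this root \cite{malgrange,kedlaya2}. At such points the lattice and the slopes are compatible with restriction to a subvariety transverse to $D$. Hence, if $X=\PP^n$ and $\Pi$ is a general line or plane, the reflexive sheaf $E|_\Pi$ is the Deligne--Malgrange lattice of $M|_\Pi$, whose polar divisor is $\Sigma|_\Pi$.

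Let $f:X\to X'$ be a finite surjective morphism of smooth varieties. Then $f_*M$ is a connection away from $f(D)$ and the branch divisor. Let $Z'$ be a prime divisor of $X'$, and let $Z$ run over the prime divisors above it, with ramification indices $e_Z$. By compatibility with field extensions, $v_{Z'}=\min_Zv_Z/e_Z$ and $\rho_{Z'}=\max_Z\rho_Z/e_Z$. In particular $f_*E$ is the Deligne--Malgrange lattice of $f_*M$.

\begin{lemma}\label{L:splitting}
Let $X=\PP^n$ with $n\geq1$, and let $d\geq\max\{1,\deg\Sigma\}$. If $E$ restricts to $\bigoplus\calO(a_l)$ on a general line, then $|a_l|\leq rd$ for all $l$.
\end{lemma}
\begin{proof}
We may assume that $n=1$ and $a_1\geq\dots\geq a_r$. Put $E_i=\bigoplus_{l\leq i}\calO(a_l)$. Call $i$ a gap if $i\in\{0,r\}$ or $a_i-a_{i+1}\geq d$. At a gap, the $\calO$-linear map $E_i\to(E/E_i)\otimes\Omega^1(\Sigma)$ induced by $\nabla$ vanishes for degree reasons. So $E_i$ and $E/E_i$ are the lattices of a subconnection and of its quotient. By \eqref{E:c1}, $\deg E_i\leq0$ and $\deg(E/E_i)\geq-(r-i)d$. At the first positive gap we get $a_i\leq0$, hence $a_1\leq(r-1)d$. At the last gap below $r$ we get $a_{i+1}\geq-d$, hence $a_r\geq-rd$.
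\end{proof}

\subsection{Good connections on surfaces}
In this subsection $Y$ is a smooth projective surface, $D$ has simple normal crossings, and $M$ is a connection of rank $r$ on $U=Y-D$. At a point $x\in D$ we use coordinates in which $D$ is $\{x_1=0\}$ or $\{x_1x_2=0\}$.

\begin{definition}
The connection $M$ is \emph{good} on $Y$ if the following holds at each $x\in D$. Over the completion at $x$, and after adjoining roots of the equations of the branches of $D$, there is a decomposition \eqref{E:HLT} in which every $\phi_\alpha$ and every $\phi_\alpha-\phi_\beta$ is either a power series, or a unit times a monomial in these equations with nonpositive exponents.
\end{definition}

Goodness is preserved by blowing up a point of $D$. We quote three results.

\begin{theorem}\label{T:quoted}
\emph{(i)} After finitely many blow-ups of points over $D$, the connection $M$ becomes good.

\emph{(ii)} Let $Y'\to Y$ be a sequence of such blow-ups for which $M$ and $\End M$ are good on $Y'$. If $\Irr_{Y'}(M)$ and $\Irr_{Y'}(\End M)$ are pulled back from divisors on $Y$, then $M$ is good on $Y$.

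\emph{(iii)} If $M$ is good on $Y$, then
\[
\chi_\dR(M)=r\chi(U)+(K_Y+D)\cdot\Irr_Y(M).
\]
\end{theorem}
\begin{proof}
Part (i) is due to Kedlaya \cite{kedlaya1} and Mochizuki \cite{mochizuki-wild}. Part (ii) is Kedlaya's numerical criterion \cite[Theorem~4.4.2]{kedlaya1}, in the form of \cite[Proposition~3.1.2 and Theorem~3.1.4]{kedlaya3}. Part (iii) is the Grothendieck--Ogg--Shafarevich formula of \cite{hu-teyssier}, whose discrepancy term vanishes for a good connection. Note that $(K_Y+D)\cdot D_j$ is minus the Euler characteristic of $D_j-\bigcup_{k\neq j}D_k$. Formulas of this type, derived from logarithmic characteristic cycles, go back to \cite{kato,xiao}.
\end{proof}

The next lemma is a global counterpart of Kedlaya's theorem that the irregularity is relatively nef \cite{kedlaya3}.

\begin{lemma}\label{L:nef}
If $M$ is good on $Y$, then $\Irr_Y(M)\cdot D_j\geq0$ for every $j$.
\end{lemma}
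\begin{proof}
Put $p_k=\irr_{D_k}(M)$. At the generic point of $D_j$, form the product of the $\phi_\alpha^{\rank R_\alpha}$ over those $\alpha$ with $v(\phi_\alpha)<0$. Its leading term does not depend on any choice, so it is a nonzero rational section $\sigma$ of $\calO(p_jD_j)|_{D_j}$. We may compute $\sigma$ near $x\in D_j$ from the decomposition at $x$, where each factor is a unit times a monomial. Hence $\ord_x\sigma=0$ if $x$ is a smooth point of $D$, and $\ord_x\sigma\geq-p_k$ if $x\in D_j\cap D_k$ with $k\neq j$. Summing over $x$ gives $p_jD_j^2\geq-\sum_{k\neq j}p_kD_k\cdot D_j$.
\end{proof}

\subsubsection{Local bases}
Let $M$ be good and let $x\in D$. Take the $\phi_\alpha$ at $x$ to be distinct and to contain no monomial without poles. They are then permuted by the Galois group, and subtracting the $\mathrm d\phi_\alpha$ gives a regular connection $\nabla^\reg_x$ on the completion of $M$ at $x$. In a suitable basis $e_1,\dots,e_r$,
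\[
\nabla_x^\reg=\mathrm d+A_1\frac{\mathrm dx_1}{x_1}+A_2\frac{\mathrm dx_2}{x_2},
\]
where $A_1,A_2$ are commuting constant matrices whose eigenvalues have real part in $[0,1)$, and $A_2=0$ at a smooth point of $D$. We take each $e_l$ in a joint generalized eigenspace, and write $w_l(x)$ and $w'_l(x)$ for the real parts of the two eigenvalues. These are the valuations of $e_l$ along $\{x_1=0\}$ and $\{x_2=0\}$. The basis is orthogonal for both valuations, and it is a basis of the completion of $E$ at $x$; compare \cite[\S4.5]{kedlaya1}.

\begin{prop}\label{P:ch2}
If $M$ is good on $Y$, then
\[
\ch_2(E)=\frac12\sum_{j,l}w_{jl}^2D_j^2+\sum_x\sum_lw_l(x)w'_l(x),
\]
where $x$ runs over the crossing points of $D$.
\end{prop}
\begin{proof}
Denote the right-hand side by $Q$. We first check that $\ch_2(E)-Q$ is unchanged by blowing up a point $x\in D$. Let $F$ be the exceptional curve. The valuation of $e_l$ along $F$ is $w_l+w'_l$, which we write as $w''_l+\epsilon_l$ with $w_l''\in[0,1)$ and $\epsilon_l\in\{0,1\}$. The new lattice contains the pull-back of $E$ with quotient $\calO_F(F)^{\oplus\sum\epsilon_l}$. So $\ch_2$ changes by $-\frac12\sum\epsilon_l$. The change in $Q$ is
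\[
\sum_l\Big(-\tfrac12\big(w_l^2+w_l'^2+w_l''^2\big)-w_lw_l'+(w_l+w_l')w_l''\Big)=-\frac12\sum_l\epsilon_l^2,
\]
which is the same number.

After further blow-ups we may therefore assume that $M$ is good in the slightly stronger sense of \cite{mochizuki-wild}, where the monomials at each point are also totally ordered. For $w\in[0,1)$, let $G_{j,w}$ be the vector bundle on $D_j$ formed by the sections of $E$ with $v_{D_j}\geq w$ modulo those with $v_{D_j}>w$. Mochizuki proves that the parabolic second Chern character of a good Deligne--Malgrange filtered bundle vanishes \cite[\S14.3]{mochizuki-wild}. Written out in our notation, this says
\begin{equation}\label{E:parabolic}
\ch_2(E)+\sum_{j,w}w\deg G_{j,w}+Q=0 .
\end{equation}

It remains to compute the degree of $G=G_{j,w}$. Put $C=D_j$. Choose rational functions $t,y$ such that $t$ is a uniformizer along $C$ and $y|_C$ is nonconstant. Let $\xi$ be the vector field with $\xi(t)=0$ and $\xi(y)=1$. The operator $\nabla^\reg_\xi$ of \ref{SS:valuation} preserves the filtration defined by $v_C$, so it induces a connection on the generic fiber of $G$. Let $\sigma$ be a nonzero rational section of $\det G$, and let $\omega$ be its connection form.

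Fix $x\in C$, with $C=\{x_1=0\}$ and $t=x_1u$. Over a finite extension of $\CC((x_2))((x_1))$, the decomposition at $x$ refines the generic one. So $\nabla^\reg-\nabla_x^\reg$ is diagonal, with eigenvalues $\mathrm d\psi$ for elements $\psi$ of the valuation ring. Replacing $\nabla^\reg$ by $\nabla_x^\reg$ thus changes $\omega$ by a sum of exact forms, and does not change its residue at $x$. Since $\xi(x_1)/x_1=-\xi(u)/u$, the connection induced by $\nabla_x^\reg$ on $G$ has matrix $-A_1\,\mathrm du/u+A_2\,\mathrm dx_2/x_2$ in the basis $\{e_l\mid w_l(x)=w\}$. Hence
\[
\Re\res_x\omega=\ord_x\sigma-w\rank G\cdot\ord_x(u|_C)+\sum_{l:\,w_l(x)=w}w'_l(x).
\]
We have $\sum_x\ord_x(u|_C)=-C^2$, because the divisor of $t$ is principal. The residue theorem gives
\[
\deg G=-w\rank G\cdot C^2-\sum_{x\in C}\ \sum_{l:\,w_l(x)=w}w'_l(x).
\]
Therefore $\sum_{j,w}w\deg G_{j,w}=-2Q$, and \eqref{E:parabolic} becomes $\ch_2(E)=Q$.
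\end{proof}

\section{Reflexive sheaves on projective space}\label{S:sheaves}

\subsection{The invariant $\kappa$}

\begin{definition}
Let $E$ be a reflexive sheaf on $\PP^n$ with $n\geq2$. Its \emph{splitting type} is the list $a_1\geq\dots\geq a_r$ such that $E$ restricts to $\bigoplus\calO(a_l)$ on a general line. We put
\[
\kappa(E)=\frac12\sum_la_l^2-\ch_2(E).
\]
\end{definition}

Clearly $\kappa(E^\vee)=\kappa(E)$, and $\kappa$ is unchanged by restriction to a general plane. The goal of this section is the following.

\begin{theorem}\label{T:sheaf}
Let $E$ be a reflexive sheaf on $\PP^n$ with $n\geq2$. Let $a\geq0$ and $k\geq1$ be integers such that $|a_l|\leq a$ for all $l$ and $\kappa(E)\leq k^2$. Then $E(m)$ is generically generated for all $m\geq6n(a+k)$.
\end{theorem}

\subsubsection{Elementary estimates}
Restricting successively to general hyperplanes shows that any torsion-free sheaf $E$ on $\PP^n$, with splitting type $(a_l)$, satisfies
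\begin{equation}\label{E:upper}
h^0(E(i))\leq\sum_lh^0(\calO_{\PP^n}(i+a_l)).
\end{equation}
Let $V$ be a vector bundle on a projective plane over an infinite field. By Riemann--Roch,
\begin{equation}\label{E:RR}
\chi(V(i))=\sum_l\chi(\calO(i+a_l))-\kappa(V).
\end{equation}
Let $\ell$ be a general line, and let $\delta_i(V)$ be the dimension of the cokernel of $H^0(V(i))\to H^0(V|_\ell(i))$. Then $h^0(V(i))=\sum_lh^0(\calO(i+a_l))-\sum_{i'\leq i}\delta_{i'}(V)$. Comparing with \eqref{E:RR} for large $i$, we find
\begin{equation}\label{E:kappa}
\kappa(V)=\sum_i\delta_i(V)\geq0 .
\end{equation}

\begin{lemma}\label{L:line}
Let $W$ be a vector bundle on $\PP^1$ which is generated by a subspace $K\subseteq H^0(W)$ of codimension $\delta$. For $t\geq0$, the subspace $K\cdot H^0(\calO(t))$ of $H^0(W(t))$ has codimension at most $\max\{\delta-t,0\}$.
\end{lemma}
\begin{proof}
The kernel of $K\otimes\calO\to W$ is $\bigoplus\calO(-b_\nu)$ with all $b_\nu\geq1$. The codimension in question is $\sum_\nu h^1(\calO(t-b_\nu))=\sum_\nu\max\{b_\nu-1-t,0\}$, and this equals $\delta$ for $t=0$.
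\end{proof}

\subsection{Modification along a hypersurface}
The obstacle to counting sections is that $H^1$ of negative twists may persist for a long time on a general plane. We remove it by enlarging the sheaf along a hypersurface of small degree. For a vector bundle $V$ on a plane, let $V^{(i)}\subseteq V$ be the double dual of the image of $H^0(V(i))\otimes\calO(-i)\to V$. These subsheaves are locally free and increase with $i$.

\begin{lemma}\label{L:plateau}
Suppose that the splitting type of $V$ lies in $[-a,a]$ and that $\kappa(V)\leq k^2$, with $k\geq1$. Then there is an integer $j$ for which $G=V^{(j)}$ has the following properties.

\emph{(i)} $G=V^{(j+1)}$, $\rank G=\rank V$, and $c_1(V)-c_1(G)\leq k$.

\emph{(ii)} $\kappa(G)\leq\frac32k^2$.

\emph{(iii)} $H^1(G(i))=0$ for $i\geq a+4k-1$.
\end{lemma}
\begin{proof}
Choose $\ell$ general with respect to $V$ and the finitely many sheaves $V^{(i)}$ that occur below. Then $V^{(i)}|_\ell(i)$ is the subsheaf of $V|_\ell(i)$ generated by the image $K_i$ of $H^0(V(i))$. Let $T_i=V|_\ell/V^{(i)}|_\ell$. A globally generated bundle on $\ell$ has no $H^1$, so $H^0(V|_\ell(i))/K_i$ surjects onto $H^0(T_i(i))$. Thus $h^0(T_i(i))\leq\delta_i(V)$.

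By \eqref{E:kappa}, some $i_0\in[a+k,a+2k]$ has $\delta_{i_0}(V)\leq k$. If $T_{i_0}$ had positive rank, it would have a direct summand $\calO(b)$ with $b\geq-a$, giving $h^0(T_{i_0}(i_0))>k$. So $T_{i_0}$ has finite length $c\leq\delta_{i_0}(V)\leq k$. By Lemma~\ref{L:line}, for all $t\geq0$,
\[
\delta_{i_0+t}(V)\leq c+\max\{\delta_{i_0}(V)-c-t,0\}\leq k .
\]
The length of $T_i$ is nonincreasing for $i\geq i_0$ and equals $c_1(V)-c_1(V^{(i)})$. So it takes the same value at $j$ and $j+1$ for some $j\in[i_0,i_0+k]$. This proves (i), with $j\leq a+3k$.

For $i\leq j$ we have $H^0(G(i))=H^0(V(i))$, hence $\delta_i(G)\leq\delta_i(V)$. In particular $\delta_j(G)\leq k$. As $K_j$ generates $G|_\ell(j)$, Lemma~\ref{L:line} gives $\delta_{j+t}(G)\leq\max\{k-t,0\}$ for $t\geq0$. By \eqref{E:kappa}, $\kappa(G)\leq k^2+k(k-1)/2$, which proves (ii). Finally, the kernel of $H^1(G(i-1))\to H^1(G(i))$ has dimension $\delta_i(G)$, so this map is injective for $i\geq j+k$. Serre vanishing now gives (iii).
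\end{proof}

\subsubsection{The generic plane}
Let $L$ be the field of rational functions in variables $b_{i\nu}$, for $0\leq i\leq2$ and $3\leq\nu\leq n$. Let $\iota:\PP^2_L\to\PP^n$ be given in homogeneous coordinates by $x_\nu=\sum_{i=0}^2b_{i\nu}x_i$. Consider the charts $x_0=1$, and let $R=\CC[x_1,\dots,x_n]$. Eliminating $b_{0\nu}$ exhibits the coordinate ring of the chart of $\PP^2_L$ as a localization of the polynomial ring $R[b_{1\nu},b_{2\nu}]_\nu$. The charts $x_1=1$ and $x_2=1$ are similar. So $\iota$ is flat, and it pulls reflexive sheaves back to vector bundles.

\begin{lemma}\label{L:descent}
Let $F$ be a reflexive sheaf on $\PP^n$, and put $V=\iota^*F$. If $V^{(j)}=V^{(j+1)}$, then there is a reflexive subsheaf $F'\subseteq F$ with $\iota^*F'=V^{(j)}$.
\end{lemma}
\begin{proof}
Put $G=V^{(j)}$. The derivations
\[
\theta_{ii'\nu}=x_i\,\partial/\partial b_{i'\nu}-x_{i'}\,\partial/\partial b_{i\nu}\qquad(0\leq i,i'\leq2)
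\]
of $L[x_0,x_1,x_2]$ raise degrees by one and kill the image of $\CC[x_0,\dots,x_n]$. They therefore induce maps $V(t)\to V(t+1)$ which satisfy the Leibniz rule. They send $H^0(V(j))$ into $H^0(V(j+1))$, which is $H^0(G(j+1))$ by hypothesis. Now $H^0(V(j))$ generates $G(j)$ outside finitely many points, and $G$ is locally free. Hence these maps send $G(t)$ into $G(t+1)$.

On the chart $x_0=1$, the derivations $\theta_{01\nu}$ and $\theta_{02\nu}$ are the partial derivatives of $R[b_{1\nu},b_{2\nu}]_\nu$ over $R$. Up to a unit, a section of $G$ on this chart is a polynomial in the $b_{1\nu},b_{2\nu}$ whose coefficients are sections of $F$. Since the characteristic is zero, repeated differentiation shows that each coefficient lies in $G$. So on this chart, and likewise on the other two, $G$ is generated by sections of the coherent sheaf $\ker(F\to\iota_*(V/G))$. We take $F'$ to be the double dual of this sheaf, noting that flat pull-back commutes with duals.
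\end{proof}

\begin{prop}\label{P:modify}
Under the hypotheses of Theorem~\ref{T:sheaf}, there is a reflexive sheaf $E^+\supseteq E$ of the same rank such that

\emph{(i)} $E^+(-k)$ embeds in $E$, and the splitting type of $E^+$ lies in $[-a,a+k]$;

\emph{(ii)} $\kappa(E^+)\leq\frac32k^2$;

\emph{(iii)} $H^1(E^+|_\Pi(i))=0$ for a general plane $\Pi$ and all $i<-(a+4k+1)$.
\end{prop}
\begin{proof}
Apply Lemma~\ref{L:plateau} to $\iota^*E^\vee$, and then Lemma~\ref{L:descent} to $F=E^\vee$. Put $E^+=F'^\vee$, so that $\iota^*E^+=G^\vee$. The determinant of $E\subseteq E^+$ is a form of degree at most $k$. It multiplies $E^+$ into $E$ in codimension one, hence everywhere. This gives (i). Part (ii) follows from $\kappa(G^\vee)=\kappa(G)$. Part (iii) holds on the generic plane by Serre duality, hence on a general plane.
\end{proof}

\subsection{Counting sections}

\subsubsection{Proof of Theorem~\ref{T:sheaf}}
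Let $E^+$ be as above, with splitting type $b_1\geq\dots\geq b_r$, and put $j_0=a+4k+1$. Take a general flag $\PP^2\subset\dots\subset\PP^n$. The restriction $E_q$ of $E^+$ to $\PP^q$ is reflexive. Put
\[
\eta_q(i)=\sum_lh^0(\calO_{\PP^q}(i+b_l))-h^0(E_q(i))+h^1(E_q(i)).
\]
For $i<-j_0$, every term of $\eta_2(i)$ vanishes. Serre duality and \eqref{E:upper} give $h^2(E_2(i))\leq\sum_lh^2(\calO(i+b_l))$. So \eqref{E:RR} yields $\eta_2(i)\leq\kappa(E^+)\leq\frac32k^2$ for all $i$.

For $q\geq3$, the long exact sequence of $0\to E_q(i-1)\to E_q(i)\to E_{q-1}(i)\to0$ gives
\[
\eta_q(i)-\eta_q(i-1)\leq\eta_{q-1}(i).
\]
Moreover $\eta_q(i)=0$ for $i\ll0$, because $E_q$ has depth at least two at every closed point. By induction on $q$ we obtain
\[
\eta_n(m)\leq\frac32k^2\binom{m+j_0+n-2}{n-2}\qquad(m\geq-j_0).
\]

Put $u=a+j_0$ and $m=a+nu$. Suppose that the sections of $E^+(m)$ generate a subsheaf of rank less than $r$. The splitting type of this subsheaf is bounded term by term by $(m+b_l)$, so \eqref{E:upper} gives $h^0(E^+(m))\leq\sum_{l<r}h^0(\calO(m+b_l))$. Hence $\eta_n(m)\geq h^0(\calO(m+b_r))$. As $b_r\geq-a$, we get
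\[
u^2\binom{nu+n-2}{n-2}\leq\binom{nu+n}{n}\leq\frac32k^2\binom{nu+u+n-2}{n-2}.
\]
The last binomial coefficient is at most $(1+1/n)^{n-2}<3$ times the first. So $u^2<\frac92k^2$, which contradicts $u>4k$.

Thus $E^+(m)$ is generically generated, and so is $E(m+k)$ by Proposition~\ref{P:modify}(i). Finally, $m+k=a+k+n(2a+4k+1)\leq6n(a+k)$. \qed

\section{Main theorem}\label{S:main}

\subsection{Statement of the main theorem}

\begin{theorem}\label{T:main}
Let $D\subset\PP^n$ be a reduced hypersurface, and let $M$ be a connection of rank $r$ on $\PP^n-D$, with Deligne--Malgrange lattice $E$ and polar divisor $\Sigma$. Let $d\geq\deg\Sigma$ be a positive integer.

\emph{(i)} If $n\geq2$, then $-30r^3d^2\leq\ch_2(E)\leq\frac12r^3d^2$.

\emph{(ii)} The sheaf $E(m)$ is generically generated for every $m\geq48nr^{3/2}d$.
\end{theorem}

The proof begins in Subsection~\ref{S:outline}. We first give the corollaries.

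\begin{corollary}\label{C:general}
Let $X\subseteq\PP^N$ be a smooth projective variety of dimension $n\geq2$ and degree $h$, with hyperplane class $H$. Let $M$ be a connection of rank $r$ on the complement of a reduced divisor $D$, and let $d\geq\Sigma\cdot H^{n-1}$ be a positive integer. Then $E(m)$ is generically generated for $m\geq48n(hr)^{3/2}(d+h^2)$, and
\[
|\ch_2(E)\cdot H^{n-2}|\leq C\,r^3d^2
\]
for a constant $C$ which depends only on $(X,H)$.
\end{corollary}
\begin{proof}
Fix a finite linear projection $f:X\to\PP^n$, with ramification divisor $R$. By the Hurwitz formula on a general curve section, the branch divisor has degree at most $h(h-1)$. By \ref{SS:functorial}, $f_*E$ is the lattice of a connection of rank $hr$ whose polar divisor has degree at most $d+h^2$. The first assertion follows because $f^*f_*E\to E$ is surjective. By Grothendieck--Riemann--Roch,
\[
\ch_2(f_*E)=\big(\ch_2(E)-\tfrac12c_1(E)\cdot R+r\tau\big)\cdot H^{n-2},
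\]
where the class $\tau$ depends only on $f$. Choose $c$ such that $cH\pm R$ are ample. Then $|c_1(E)\cdot R\cdot H^{n-2}|\leq crd$ by \eqref{E:c1}, and the second assertion follows.
\end{proof}

\begin{corollary}\label{C:pfaffian}
In the situation of Theorem~\ref{T:main}, $M$ has a basis over $\CC(x_1,\dots,x_n)$ in which
\[
\nabla=\mathrm d+\frac1q\sum_{i=1}^nA_i\,\mathrm dx_i,
\]
where $q$ and the entries of the $A_i$ are polynomials of degree at most $50nr^{5/2}d$.
\end{corollary}
\begin{proof}
Let $\omega$ generate $\det E$ over $\Aff^n$. Since $c_1(E)\leq0$ by \eqref{E:c1}, sections $u_l\in H^0(E(t_lH_\infty))$ satisfy
\begin{equation}\label{E:wedge}
u_1\wedge\dots\wedge u_r=g\omega\quad\text{for a polynomial $g$ with }\deg g\leq t_1+\dots+t_r .
\end{equation}
Put $m=\lceil48nr^{3/2}d\rceil\leq49nr^{3/2}d$. Choose $s_1,\dots,s_r\in H^0(E(mH_\infty))$ with $s_1\wedge\dots\wedge s_r=g\omega\neq0$. Let $f$ be the affine equation of $\Sigma$. The vector field $\partial_i$ is regular on $\PP^n$ and vanishes along $H_\infty$. Hence $f\nabla_{\partial_i}s_l\in H^0(E((m+d)H_\infty))$. By Cramer's rule and \eqref{E:wedge}, $fg\nabla_{\partial_i}s_l$ is a combination of $s_1,\dots,s_r$ with polynomial coefficients of degree at most $rm+d$. Take $q=fg$.
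\end{proof}

For the next corollary, let $W_n=\CC\langle x_1,\dots,x_n,\partial_1,\dots,\partial_n\rangle$ be the Weyl algebra, filtered by total degree. The \emph{multiplicity} $e$ of a nonzero holonomic module is defined by $\dim F_i\sim e\,i^n/n!$, for any good filtration $F_\bullet$.

\begin{corollary}\label{C:weyl}
Every holonomic $W_n$-module $\calM$ of multiplicity $e$ is the quotient of $W_n^{\oplus e}$ by a submodule generated by vectors whose entries have degree at most $600ne^{5/2}$.
\end{corollary}
\begin{proof}
The support of $\operatorname{gr}^F\calM$ is a cone of dimension $n$ in $\CC^{2n}$. The group $\mathrm{Sp}_{2n}$ acts on $W_n$ preserving degrees, and it acts transitively on $\PP^{2n-1}$. By Kleiman's transversality theorem, we may thus assume that the cone meets $\{x_1=\dots=x_n=0\}$ only at the origin. Then $\operatorname{gr}^F\calM$ and $\calM$ are finite over $\CC[x_1,\dots,x_n]$. So $\calM$ is the module of sections of a connection $M$ on $\Aff^n$, and comparing Hilbert polynomials shows that $\rank M=e$.

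The Rees module $\bigoplus F_i$ defines a torsion-free coherent extension $L$ of $M$ to $\PP^n$ with $\partial_iL\subseteq L(H_\infty)$. The Euler field $\sum x_i\partial_i$ sends $L$ into $L(2H_\infty)$, so the highest slope along $H_\infty$ is at most $2$. Theorem~\ref{T:main} therefore applies with $d=3$. Moreover, \eqref{E:slope} applied to $x_1\partial_i$ gives $\partial_iE(tH_\infty)\subseteq E((t+1)H_\infty)$ for all $t$.

Choose $m\leq147ne^{3/2}$ and $s_1,\dots,s_e\in H^0(E(mH_\infty))\subseteq\calM$ with $s_1\wedge\dots\wedge s_e=g_0\omega\neq0$. Let $p\in\Aff^n$. By \eqref{E:wedge}, $g_0$ vanishes at $p$ to order at most $em$. So some derivative of $g_0\omega$ of order at most $em$ is nonzero at $p$. By the Leibniz rule there are multi-indices $I_l$ with $\sum|I_l|\leq em$ such that the elements $u_l=\partial^{I_l}s_l$ form a basis at $p$. In particular the $s_l$ generate $\calM$ over $W_n$.

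Write $u_1\wedge\dots\wedge u_e=g\omega$, so that $g(p)\neq0$ and $\deg g\leq2em$. For each $u$ among the $s_l$ and the $\partial_iu_l$, Cramer's rule gives a relation
\begin{equation}\label{E:cramer}
gu=\sum_lc_lu_l,\qquad\deg c_l\leq3em+1 .
\end{equation}
As a $W_n$-linear relation among the $s_l$, it has degree at most $4em+1\leq600ne^{5/2}$.

Let $\calM'$ be the module presented by the generators $s_l$ and all their relations of degree at most $4em+1$. By \eqref{E:cramer}, the span of the $u_l$ over $\CC[x_1,\dots,x_n,g^{-1}]$ in $\calM'[g^{-1}]$ contains the $s_l$ and is stable under the $\partial_i$. So it is all of $\calM'[g^{-1}]$. The $u_l$ map to a basis of $\calM[g^{-1}]$, hence $\calM'\to\calM$ is an isomorphism near $p$. As $p$ was arbitrary, $\calM'\cong\calM$.
\end{proof}

\begin{example}\label{X:sharp}
Let $k\geq2$ be even and write $x=x_1$. Define a connection $M_2$ on $\Aff^n$ by $\nabla e_1=e_2\,\mathrm dx$ and $\nabla e_2=(x^{2k}+1)e_1\,\mathrm dx$. In the basis $e_1,x^{-k}e_2$ its matrix is
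\[
\begin{pmatrix}0&1\\1&0\end{pmatrix}x^k\,\mathrm dx-\begin{pmatrix}0&0\\0&k\end{pmatrix}\frac{\mathrm dx}x
\]
plus a term which is regular at the generic point of $H_\infty$. Formal diagonalization shows that the slope is $k+1$, and that this basis is orthogonal with both valuations equal to $k/2$. So the lattice of $M_2$ is $\calO(k/2)\oplus\calO(-k/2)$. For $M=\Sym^{r-1}M_2$ with $r\geq2$, we obtain $d=\deg\Sigma=k+2$ and
\[
E=\bigoplus_{i=0}^{r-1}\calO\big((r-1-2i)k/2\big),\qquad\ch_2(E)=\frac{(r^3-r)(d-2)^2}{24}.
\]
Thus the bound $|\ch_2(E)|\leq30r^3d^2$ is sharp up to the constant. The sheaf $E(m)$ is generically generated only if $m\geq(r-1)(d-2)/2$. Finally, a system as in Corollary~\ref{C:pfaffian} of degree $t$ has slope at most $t+1$ along $H_\infty$, so any such system presenting $M$ has $t\geq d-2$.
\end{example}

\subsection{Outline of the proof}\label{S:outline}
Everything follows from one estimate on the plane.

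\begin{prop}\label{P:kappa}
In the situation of Theorem~\ref{T:main} with $n=2$, we have $\kappa(E)\leq30r^3d^2$.
\end{prop}

We prove it in Subsection~\ref{S:resolution}, after counting blow-ups in Subsection~\ref{S:count}.

\subsubsection{Proof of Theorem~\ref{T:main}}
For $n=1$ the theorem follows from Lemma~\ref{L:splitting}. Let $n\geq2$. Restricting to a general plane by \ref{SS:functorial}, and using \eqref{E:kappa} and Proposition~\ref{P:kappa}, we get $0\leq\kappa(E)\leq30r^3d^2$. Lemma~\ref{L:splitting} gives $0\leq\sum a_l^2\leq r^3d^2$, and (i) follows. For (ii), apply Theorem~\ref{T:sheaf} with $a=rd$ and $k=\lceil\sqrt{30}\,r^{3/2}d\rceil\leq7r^{3/2}d$. \qed

\subsection{Counting blow-ups}\label{S:count}
In this subsection $D\subset\PP^2$ is a reduced curve of degree $d_0$ \emph{which contains the line $H_\infty$}, and $U=\PP^2-D$.

\begin{lemma}\label{L:euler}
Let $N$ be a connection of rank $s$ on $U$ whose polar divisor $\Sigma$ has degree at most $d$. Then $\chi_\dR(N)\leq s(d^2+1)$.
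\end{lemma}
\begin{proof}
Since $U$ is affine and $\dim H^0_\dR\leq s$, it suffices to show that $h=\dim H^2_\dR$ is at most $sd^2$. Put $\calN=\Gamma(U,N)$, so that $H^2_\dR=\calN/(\partial_1\calN+\partial_2\calN)$. Lift a basis of this quotient to $u_1,\dots,u_h\in\calN$.

We claim that the elements $\partial^Iu_j$ are linearly independent over $\CC$. Given a nontrivial relation $\sum c_{J,j}\partial^Ju_j=0$, choose $I$ with $|I|$ minimal such that some $c_{I,j}\neq0$, and multiply the relation by $x^I$. For $|J|\geq|I|$, the operator $x^I\partial^J$ is congruent modulo $\partial_1W_2+\partial_2W_2$ to $(-1)^{|I|}I!$ if $J=I$, and to zero otherwise. Hence $\sum_jc_{I,j}u_j$ vanishes in $H^2_\dR$, a contradiction.

Let $E_N$ be the lattice of $N$. The $u_j$ lie in $H^0(E_N(t_0\Sigma))$ for some $t_0$, and $\partial_i$ sends $E_N(t\Sigma)$ into $E_N((t+1)\Sigma)$. Therefore, as $t\to\infty$,
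\[
h\binom{t+2}2\leq h^0\big(E_N((t_0+t)\Sigma)\big)\leq\frac{sd^2t^2}2+O(t).
\]
So $h\leq sd^2$.
\end{proof}

\begin{prop}\label{P:count}
Let $M$ be a connection of rank $r$ on $U$ whose polar divisor has degree at most $d$. There is a sequence $Y\to\PP^2$ of at most $6r^2d^2$ blow-ups of points over $D$ such that the preimage of $D$ has simple normal crossings and $M$ is good on $Y$.
\end{prop}
\begin{proof}
We first resolve $D$. The successive singular points of its strict transform have multiplicities $\mu_i\geq2$ with $\sum\mu_i(\mu_i-1)\leq d_0(d_0-1)$. So at most $d_0^2/2$ blow-ups make the strict transform smooth. It then meets the reduced exceptional divisor with total multiplicity at most $\sum\mu_i\leq d_0^2$. A point of intersection multiplicity $\nu$ needs at most $\nu$ further blow-ups. Thus at most $2d^2$ blow-ups produce a surface $Y_0$ on which the preimage of $D$ has simple normal crossings.

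By Theorem~\ref{T:quoted}(i), further blow-ups give $\pi:Y^+\to\PP^2$ on which both $M$ and $\End M$ are good. Let $D^+$ be the reduced preimage of $D$. Let $F_i$ be the total transforms on $Y^+$ of the exceptional curves of all the blow-ups in $\pi$. Then $F_i^2=-1$, $F_i\cdot F_{i'}=0$ for $i\neq i'$, and $K_{Y^+}=\pi^*K_{\PP^2}+\sum F_i$.

Let $N$ be $M$ or $\End M$, and let $s$ be its rank. Put $P=\Irr_{Y^+}(N)$ and $P_0=\Irr_{\PP^2}(N)$, and write
\[
P=\pi^*P_0-\sum_im_i(N)F_i,\qquad m_i(N)=P\cdot F_i .
\]
By Lemma~\ref{L:nef}, $P$ is nonnegative on every effective divisor supported on $D^+$. Hence $P\cdot D^+\geq0$, and the integers $m_i(N)$ are nonnegative. Also $m_i(N)\geq m_{i'}(N)$ whenever the $i'$-th center lies over the $i$-th, since $F_i-F_{i'}$ is then effective. By Theorem~\ref{T:quoted}(iii),
\begin{align*}
\sum_im_i(N)&=3\deg P_0+K_{Y^+}\cdot P\\
&\leq3\deg P_0+(K_{Y^+}+D^+)\cdot P=3\deg P_0+\chi_\dR(N)-s\chi(U).
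\end{align*}
We have $\deg P_0\leq s(d-d_0)$ and $\chi(U)=3-\chi(D)\geq2-d_0$. With Lemma~\ref{L:euler} this gives
\[
\sum_im_i(N)\leq s(d^2+3d-2d_0-1)\leq s(d^2+3d-3)\leq2sd^2 .
\]

So at most $2(r+r^2)d^2\leq4r^2d^2$ indices $i$ satisfy $m_i(M)+m_i(\End M)>0$. If an index has this property, so do the indices of all centers below it. We may therefore perform only these blow-ups and those leading to $Y_0$. This yields a smooth surface $Y$ between $Y^+$ and $Y_0$ from which both $\Irr_{Y^+}(M)$ and $\Irr_{Y^+}(\End M)$ are pulled back. By Theorem~\ref{T:quoted}(ii), $M$ is good on $Y$.
\end{proof}

\begin{remark}
The order $r^2d^2$ cannot be improved. Take $M=\bigoplus_{i=1}^r\Exp(f_i)$ on $\Aff^2$, for general polynomials $f_i$ of degree $d-1$. On a surface where $M$ is good, each $f_i-f_j$ is a morphism to $\PP^1$. This needs $(d-1)^2$ blow-ups for each pair $i<j$, and different pairs have disjoint base points.
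\end{remark}

\subsection{Calculation on the resolution}\label{S:resolution}

\subsubsection{Proof of Proposition~\ref{P:kappa}}
Add the line $H_\infty$ to $D$. This does not change $E$, and the new polar divisor has degree at most $d+1\leq2d$. In particular $d_0=\deg D\leq2d$. Proposition~\ref{P:count} provides $\pi:Y\to\PP^2$, composed of $b\leq24r^2d^2$ blow-ups, on which $M$ is good. Let $E_Y$ be the lattice of $M$ on $Y$, and let $D_j$ now denote the components of the preimage of $D$. There are at most $b+d_0$ of them. The exceptional ones have negative self-intersection, so $\sum_j\max\{D_j^2,0\}\leq d_0^2$.

The terms at the crossing points in Proposition~\ref{P:ch2} are nonnegative. Riemann--Roch and \eqref{E:c1} therefore give
\[
\chi(E_Y)=r-\tfrac12K_Y\cdot c_1(E_Y)+\ch_2(E_Y)\geq r+\frac12\sum_{j,l}\big(w_{jl}^2D_j^2+w_{jl}K_Y\cdot D_j\big).
\]
By adjunction $K_Y\cdot D_j\geq-2-D_j^2$. Hence for $w\in[0,1)$,
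\[
\tfrac12\big(w^2D_j^2+wK_Y\cdot D_j\big)\geq-\tfrac12w(1-w)D_j^2-w\geq-\tfrac18\max\{D_j^2,0\}-1 .
\]
Summing, we find
\[
\chi(E_Y)\geq-r\big(b+d_0+d_0^2/8\big)\geq-27r^3d^2 .
\]

The sheaf $\pi_*E_Y$ is a subsheaf of finite colength in $E$, and $R^1\pi_*E_Y$ has finite length. So $\chi(E)\geq\chi(\pi_*E_Y)\geq\chi(E_Y)$. By Lemma~\ref{L:splitting}, $\chi(\calO(a_l))\leq(rd+1)(rd+2)/2\leq3r^2d^2$ for each $l$. Finally, \eqref{E:RR} gives
\[
\kappa(E)=\sum_l\chi(\calO(a_l))-\chi(E)\leq3r^3d^2+27r^3d^2=30r^3d^2 .
\]
This completes the proof of Proposition~\ref{P:kappa}, and of Theorem~\ref{T:main}. \qed

\begin{remark}
For an irreducible connection on an open subset of $\PP^2$, the exponent $3/2$ in Theorem~\ref{T:main}(ii) can be lowered to $1$, the order found in Example~\ref{X:sharp}. Indeed, $H^2(E(9rd))=0$ by \eqref{E:upper} and Serre duality, while $\chi(E(9rd))\geq32r^3d^2-\kappa(E)>0$. So $E(9rd)$ has a nonzero section. By irreducibility its derivatives of order less than $r$ span the generic stalk, and each derivative costs a twist by at most $d$. Hence $E(10rd)$ is generically generated. We do not know whether the exponent $1$ is valid in general.
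\end{remark}

\end{document}
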